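\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{ntheo}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{example}[theo]{Example}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hyp}{\mathbb{H}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\tG}{\widetilde{\mathbf{G}}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\bs}{\backslash}

\begin{document}
\title{Isospectral locally symmetric spaces and their scissors congruence classes}
\author{Claude}
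\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\bf Abstract}\end{center}
{\small We prove that two compact locally symmetric spaces of noncompact type with representation equivalent fundamental groups are scissors congruent up to a multiple: some number of copies of the first can be cut into finitely many subanalytic pieces and reassembled into the same number of copies of the second. The spaces may have any dimension and any rank, and they need not be arithmetic, irreducible or commensurable. For real hyperbolic manifolds the pieces are polytopes. When the Euler characteristic is not zero, equality of volumes is enough. The proof reduces the problem to the Borel regulators of all Galois conjugates of a lattice. For odd-dimensional hyperbolic manifolds we recover these from the trace formula, by twisting the signature operator with discontinuous representations of the isometry group.

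\noindent{\bf Key words:} locally symmetric space, isospectrality, scissors congruence, Borel regulator, eta invariant, inner form

\noindent{\bf MSC 2020:} 58J53, 22E40, 52B45, 58J28, 20G30.}

\section*{Introduction}

Let $X$ be a symmetric space of noncompact type and let $G$ be the identity component of its isometry group. Let $\Gamma_1$, $\Gamma_2$ be torsion-free cocompact lattices in $G$, and put $M_i=\Gamma_i\bs X$. The two lattices are \emph{representation equivalent} if the $G$-modules $L^2(\Gamma_1\bs G)$ and $L^2(\Gamma_2\bs G)$ are isomorphic. In that case $M_1$ and $M_2$ are isospectral on functions, on forms and on all natural bundles (\cite{DG}). In the examples given by Sunada's method, $M_1$ and $M_2$ cover a common orbifold, so they are assembled from the same number of copies of one tile (\cite{Su}, \cite{Be}). One would like to know how much of this picture is forced by the spectrum.

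This question is usually asked in terms of commensurability. Reid proved that isospectral arithmetic hyperbolic manifolds of dimension $2$ or $3$ are commensurable (\cite{Rei}). Prasad and Rapinchuk treated arithmetic quotients of absolutely simple groups outside the types $A_n$ ($n>1$), $D_{2n+1}$ and $E_6$, assuming Schanuel's conjecture in higher rank (\cite{PR1}, \cite{PR2}; see \cite{Ga} for $D_4$). Their method compares the maximal tori of two algebraic groups. It uses local-global principles for embeddings of tori, which Lee later studied for all reductive groups by means of embedding functors (\cite{Le}). There are two limits to this approach. First, commensurability is false in general, by the examples of Lubotzky, Samuels and Vishne (\cite{LSV}). Second, a non-arithmetic lattice cannot be recovered from an algebraic group, and here the question is open even for surfaces (cf.~\cite{BS}).

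We show that the cut-and-paste part of Sunada's picture survives in all cases. Write $N\cdot M$ for the disjoint union of $N$ copies of $M$. Two spaces are \emph{scissors congruent} if they can be cut into finitely many subanalytic pieces which are pairwise congruent under isometries of $X$. For the formal definition, see Section~\ref{s:sc}.

\begin{ntheo}
Suppose that $\Gamma_1$ and $\Gamma_2$ are representation equivalent. Then there is an integer $N\geq1$ such that $N\cdot M_1$ and $N\cdot M_2$ are scissors congruent.
\end{ntheo}

In constant curvature we obtain scissors congruence in the classical sense, and we allow arbitrary isometries. Recall that two manifolds are \emph{strongly isospectral} if every natural self-adjoint elliptic operator has the same spectrum on both.

\begin{ntheo}
Let $M_1$, $M_2$ be strongly isospectral closed real hyperbolic manifolds of any dimension. Then, for some $N\geq1$, the spaces $N\cdot M_1$ and $N\cdot M_2$ can be cut into finitely many pairwise congruent polytopes.
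\end{ntheo}

The hyperbolic form of Hilbert's third problem predicts that the volume alone should suffice here (cf.~\cite{Ne}). In odd dimensions this depends on open problems about the rational independence of regulators. Our results use no conjecture. For a large class of symmetric spaces we do show that the volume suffices.

\begin{ntheo}
Let $M_1$, $M_2$ be compact manifolds covered by $X$, with the same volume and with nonzero Euler characteristic. Then $N\cdot M_1$ and $N\cdot M_2$ are scissors congruent for some $N\geq1$.
\end{ntheo}

For these spaces, isospectrality on functions is therefore enough. We do not know if it is enough in general, and we do not settle the commensurability of non-arithmetic isospectral manifolds.

The first part of the proof concerns the fundamental class of $M_i$ in the homology of $G$ made discrete. This class determines the scissors congruence class. Using a theorem of Borel and Yang (\cite{BY}), we show that for a lattice with algebraic entries it is determined, up to torsion, by characteristic numbers formed from the Borel classes of all Galois conjugates of the lattice (Theorem~\ref{t:crit}). For hyperbolic $3$-manifolds a description of this kind is due to Neumann and Yang (\cite{NY}), and Goncharov attached a class in $K$-theory to every odd-dimensional hyperbolic manifold (\cite{Go}).

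The second part shows that these numbers are spectral invariants. For arithmetic lattices they depend only on an inner class of algebraic groups, which is why the examples of \cite{LSV} cause no difficulty. For complex hyperbolic manifolds the Borel classes vanish, by a theorem of Reznikov (\cite{Rez}). There remain the non-arithmetic real hyperbolic manifolds of odd dimension. Here we observe that Galois conjugation defines a discontinuous representation of the whole group $G$. Its character is a class function on $G$, and so it can be inserted in the trace formula. The regulator is then the imaginary part of the eta invariant of a non-self-adjoint operator. The relation between eta invariants and regulators goes back to Atiyah, Patodi and Singer (\cite{APS}; see also \cite{JW}, \cite{MZ}). The trace formulas with non-unitary twists are due to M\"uller and Spilioti (\cite{Mu}, \cite{Sp}).

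\section{Notation and general facts}

This section fixes the notation and collects the known theorems on lattices and on characteristic classes that we need.

\subsection{Lattices}

We orient $X$ and let $d$ be its dimension. Let $\widehat G$ be the full isometry group of $X$. We fix an adjoint semisimple $\Q$-group $\bG$ with $G=\bG(\R)^\circ$, and we let $\tG$ be its simply connected cover. When $X$ is the real hyperbolic space $\hyp^n$, we take for $\bG$ the adjoint group of the form $-x_0^2+x_1^2+\dots+x_n^2$. In that case $s$ denotes the reflection $x_n\mapsto-x_n$, and $\Gamma^s=s\Gamma s^{-1}$.

Throughout, a \emph{lattice} is a torsion-free cocompact discrete subgroup. It lies in $G$ unless we say otherwise. We put $v(\Gamma)=\vol(\Gamma\bs X)$.

A lattice $\Gamma$ is \emph{algebraic} if some $G$-conjugate of $\Gamma$ lies in $\bG(\overline\Q)$. It is \emph{arithmetic} if there are an adjoint semisimple $\Q$-group $\bH$ and a surjective homomorphism $\pi:\bH_\R\to\bG_\R$ with anisotropic kernel such that $\Gamma$ is commensurable with $\pi(\bH(\Z))$. Arithmetic lattices exist in every $G$ (\cite{Bo}).

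Write $G=\prod_{j\in I}G_j$ as a product of simple groups. For $J\subseteq I$, let $G_J=\prod_{j\in J}G_j$, let $X_J$ be the corresponding factor of $X$, and let $\Gamma_J=\Gamma\cap G_J$.

\begin{theo}\label{t:lat}
Let $\Gamma$ be a lattice.
\begin{itemize}
\item[(i)] There is a partition of $I$ into subsets $J$, called the blocks of $\Gamma$, such that each $\Gamma_J$ is an irreducible lattice in $G_J$ and $\prod_J\Gamma_J$ has finite index in $\Gamma$. An element $\gamma\neq1$ of $\Gamma_J$ has a nontrivial component in $G_j$ for every $j\in J$.
\item[(ii)] If $\Gamma$ is irreducible and $X$ is not a real or complex hyperbolic space, then $\Gamma$ is arithmetic.
\item[(iii)] If $\Gamma$ is arithmetic, or if $\Gamma$ is irreducible and $X\neq\hyp^2$, then $\Gamma$ is algebraic.
\end{itemize}
\end{theo}
\begin{proof}
For (i), see \cite{Ra}, Chap.~V. Part (ii) is the arithmeticity theorem (\cite{Ma}, \cite{Co}, \cite{GS}). The second case of (iii) is a consequence of Weil's rigidity theorem (\cite{Ra}, Chap.~VI and VII). In the first case, $\pi$ is $G$-conjugate to a homomorphism defined over the real closed field $\overline\Q\cap\R$. An element of $G$ which normalizes a Zariski-dense subgroup of $\bG(\overline\Q)$ lies in $\bG(\overline\Q)$, since $\bG$ is adjoint. So $\Gamma$ is algebraic.
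\end{proof}

\subsection{Representation equivalence}\label{s:nu}

For a lattice $\Gamma$, define a positive Radon measure $\nu_\Gamma$ on $G$ by
$$\int_G f\,d\nu_\Gamma=\frac{1}{\vol(\Gamma\bs G)}\int_{\Gamma\bs G}\ \sum_{\gamma\in\Gamma}f(g^{-1}\gamma g)\,dg .$$
It is carried by the countably many conjugacy classes which meet $\Gamma$. It is nonzero on each of them, and $\nu_\Gamma(\{1\})=1$. For a lattice in $\widehat G$, the same formula defines a measure on $\widehat G$.

\begin{lemma}\label{l:nu}
\begin{itemize}
\item[(i)] If $\Gamma_1$ and $\Gamma_2$ are representation equivalent in $G$, or in $\widehat G$, then $v(\Gamma_1)=v(\Gamma_2)$ and $\nu_{\Gamma_1}=\nu_{\Gamma_2}$.
\item[(ii)] If $\Gamma_1,\Gamma_2\subset G$ and $\nu_{\Gamma_1}=\nu_{\Gamma_2}$, then $\Gamma_1$ and $\Gamma_2$ have the same blocks, and $\nu_{\Gamma_{1,J}}=\nu_{\Gamma_{2,J}}$ for each block $J$.
\end{itemize}
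\end{lemma}
\begin{proof}
By the Selberg trace formula, $\vol(\Gamma\bs G)\,\nu_\Gamma$ is the character of $L^2(\Gamma\bs G)$. Its mass at $1$ is the covolume. The same holds for $\widehat G$. This gives (i).

Call $\{j:\gamma_j\neq1\}$ the support of $\gamma$. An element $\gamma\neq 1$ of $\Gamma$ has a nontrivial power in $\prod_J\Gamma_J$, so its support contains a block. Thus the blocks are the minimal nonempty supports of elements of $\Gamma$. They depend only on the conjugacy classes which meet $\Gamma$, and hence only on $\nu_\Gamma$.

Now let $f\in C_c(G_J)$, extended by zero to $G$. Since $G_J$ is normal,
$$\sum_{\gamma\in\Gamma}f(g^{-1}\gamma g)=\sum_{\gamma\in\Gamma_J}f(g_J^{-1}\gamma g_J),$$
where $g_J$ is the component of $g$ in $G_J$. The average of this function over $\Gamma\bs G$ equals its average over the finite cover $\prod_{J'}\Gamma_{J'}\bs G_{J'}$. Therefore $\nu_{\Gamma_J}$ is the restriction of $\nu_\Gamma$ to $G_J$.
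\end{proof}

\subsection{Borel classes}

By van Est's theorem, the continuous cohomology $H^*_\ct(G,\C)$ is the algebra of $G$-invariant differential forms on $X$. The restriction of such a class to a lattice $\Gamma$ is the de Rham class of the form on $\Gamma\bs X$. Similarly, the invariant form $\tr\big((h^{-1}dh)^{2j-1}\big)$ on the space of positive definite Hermitian matrices defines the \emph{Borel class}
$$b_{2j-1}\in H^{2j-1}_\ct(\GL_m(\C),\C),\qquad j\geq1 .$$
It can be pulled back along any homomorphism $\rho$ from an abstract group to $\GL_m(\C)$. If the image of $\rho$ is relatively compact, then $\rho^*b_{2j-1}=0$. If the image lies in $\mathrm{SL}_m(\C)$, then $\rho^*b_1=0$.

\begin{prop}\label{p:gen}
The algebra $H^*_\ct(\tG(\C),\C)$ is generated by the classes $\tau^*b_{2j-1}$, where $\tau$ runs through the algebraic representations of the simple factors of $\bG_\C$. For any algebraic representation $\tau$ of $\bG_\C$, the class $\tau^*b_{2j-1}$ depends only on the invariant polynomial $Y\mapsto\tr(d\tau(Y)^j)$ on the Lie algebra.
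\end{prop}
\begin{proof}
By van Est's theorem, this algebra is the algebra of invariant alternating forms on the Lie algebra of $\bG_\C$. It is generated by the transgressions of the invariant polynomials of the simple factors, and $\tau^*b_{2j-1}$ is a fixed nonzero multiple of the transgression of $\tr(d\tau(Y)^j)$ (\cite{GHV}, Chap.~VI). These traces span the invariant polynomials. Indeed, the characters of a simple factor span the Weyl-invariant regular functions on a maximal torus, and one takes Taylor expansions at the identity.
\end{proof}

\begin{theo}[Borel--Yang]\label{t:BY}
For every number field $K$, the natural map
$$\bigotimes_{w\mid\infty}H^*_\ct(\tG(K_w),\C)\longrightarrow H^*(\tG(K),\C)$$
is an isomorphism. On the right, $\tG(K)$ is a discrete group.
\end{theo}
\begin{proof}
For simply connected absolutely almost simple groups, this is \cite{BY}, Thm.~2.1. The group $\tG_K$ is a product of Weil restrictions of such groups, so the K\"unneth formula gives the general case.
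\end{proof}

\begin{theo}[Reznikov]\label{t:Rez}
Let $M$ be a compact K\"ahler manifold and let $\rho:\pi_1(M)\to\mathrm{SL}_m(\C)$ be a homomorphism. Then $\rho^*b_{2j-1}=0$ in $H^{2j-1}(M,\C)$ for all $j\geq2$.
\end{theo}
\begin{proof}
\cite{Rez}, 1.4.
\end{proof}

\subsection{Eta invariants of flat bundles}\label{s:eta}

Let $M$ be a closed oriented Riemannian manifold of odd dimension $n$. Let $\rho:\pi_1(M)\to\GL_m(\C)$ be a homomorphism, not necessarily unitary. Let $B_\rho$ be the odd signature operator on forms of even degree with values in the flat bundle defined by $\rho$. Its lift to the universal cover is $B\otimes1$, where $B$ is the untwisted operator.

The operator $B_\rho$ differs from a self-adjoint Dirac operator by a term of order zero. Hence its spectrum is discrete and lies in a horizontal strip. Let $\mu(\lambda)$ be the algebraic multiplicity of $\lambda$ as an eigenvalue. The series
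$$\eta(u)=\sum_{\mathrm{Re}\,\lambda>0}\big(\mu(\lambda)-\mu(-\lambda)\big)\lambda^{-u}$$
converges for $\mathrm{Re}\,u$ large. It has a meromorphic continuation which is regular at $u=0$ (\cite{APS}, p.~93).

\begin{theo}\label{t:eta}
There is a constant $\kappa_n\neq0$, depending only on $n$, such that
$$\mathrm{Im}\,\eta(0)=\kappa_n\,\langle\rho^*b_n,[M]\rangle$$
whenever $M$ has constant curvature.
\end{theo}
\begin{proof}
Formula (3.4) of \cite{MZ} expresses $\mathrm{Im}\,\eta(0)$ as $\int_M L(TM)\sum_j a_j\,\rho^*b_{2j-1}$, where the $a_j$ are explicit nonzero constants and $L$ is the Hirzebruch class. In constant curvature the Pontryagin forms vanish, so $L(TM)$ is a nonzero constant.
\end{proof}

\section{Scissors congruence and fundamental classes}

Let $G^\delta$ be the group $G$ with the discrete topology. In this section we attach to a lattice $\Gamma$ a scissors congruence class $p(\Gamma)$ and a homology class $z(\Gamma)$ of $G^\delta$. We first show that $z(\Gamma)$ determines $p(\Gamma)$. We then give a numerical criterion for the equality of such homology classes.

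\subsection{The scissors congruence group}\label{s:sc}

A \emph{piece} is a relatively compact subanalytic subset of $X$. Pieces are stable under isometries, finite unions and differences, and the boundary of a piece has measure zero. We ignore sets of measure zero throughout. When $X=\hyp^n$, everything below also holds if ``piece'' means a polytope, that is, a finite union of geodesic simplices.

\begin{defn}
Let $A$ and $A'$ be abstract disjoint unions of finitely many pieces. They are \emph{scissors congruent}, written $A\sim A'$, if there are finite partitions $A=\bigsqcup A_i$ and $A'=\bigsqcup A_i'$ into pieces, and $g_i\in\widehat G$ with $g_iA_i=A_i'$. A compact manifold $\Gamma\bs X$ is represented by a Dirichlet domain of $\Gamma$.
\end{defn}

Let $\sF(X)$ be the additive group generated by the indicator functions of pieces. Let $\sP(X)$ be its group of $\widehat G$-coinvariants. We write $\{A\}$ for the class of $A$ in $\sP(X)$. The next lemma is Zylev's cancellation theorem (cf.~\cite{Sa}, Chap.~1). We recall the argument, since our pieces need not be polytopes.

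\begin{lemma}\label{l:zylev}
We have $\{A\}=\{A'\}$ if and only if $A\sim A'$.
\end{lemma}
\begin{proof}
We first show that there is $c\in(0,1)$ with the following property: if $\vol(Q)<c\,\vol(P)$, then $Q$ is scissors congruent to a part of $P$. For small $r$, choose a piece $D_r$ which contains a ball of radius $2r$ and lies in a ball of radius $ar$, with $a$ independent of $r$. Let $\beta(r)$ be the volume of a ball of radius $r$, and let $r\to0$. Using maximal separated sets, we can cover $Q$ by at most $(\vol(Q)+o(1))/\beta(r)$ translates of $D_r$, and we can place at least $(\vol(P)-o(1))/\beta(2ar)$ disjoint translates of $D_r$ in $P$. Hence $c=(2a)^{-d}$ works.

Suppose that $\{A\}=\{A'\}$. We may assume that the common volume is positive. There is an identity
$$1_A+\sum_i1_{g_iC_i}=1_{A'}+\sum_i1_{C_i}$$
with pieces $C_i$ and $g_i\in\widehat G$. Cutting along all the pieces which occur gives a scissors congruence $\varphi:A\sqcup C\to A'\sqcup C$, where $C=\bigsqcup C_i$. We may cut $C$ into small parts and cancel them one at a time, so we may assume that $\vol(C)<c\,\vol(A')/2$. Then $A'\smallsetminus\varphi(C)$ contains a part $C'\sim C$. Exchange $\varphi(C)$ with $C'$, and then $C'$ with $C$. This changes $\varphi$ into a scissors congruence which maps $C$ onto $C$, and hence $A$ onto $A'$. The converse is clear.
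\end{proof}

Let $D$ be a Dirichlet domain for a lattice $\Gamma\subset\widehat G$, and let $f\in\sF(X)$. Writing $f=\sum_\gamma f\cdot1_{\gamma D}$, we see that
\begin{equation}\label{e:dom}
\text{if }\ \sum_{\gamma\in\Gamma}f(\gamma x)=1\ \text{ almost everywhere, then }\ \{f\}=\{D\}.
\end{equation}
So the class $\{\Gamma\bs X\}=\{D\}$ is well defined, and it is multiplied by the degree in a finite cover. We put
$$p(\Gamma)=\{\Gamma\bs X\}\otimes v(\Gamma)^{-1}\in\sP(X)\otimes_\Z\R .$$
This element does not change when $\Gamma$ is replaced by a subgroup of finite index or by a $\widehat G$-conjugate. A product of subanalytic pieces is a piece. Hence, for $\Gamma\subset G$,
\begin{equation}\label{e:prod}
p(\Gamma)=\prod_J p(\Gamma_J),
\end{equation}
where $J$ runs through the blocks of $\Gamma$.

\begin{lemma}\label{l:mult}
Let $M_i=\Gamma_i\bs X$, and suppose that $p(\Gamma_1)=p(\Gamma_2)$. Then $N_1\cdot M_1\sim N_2\cdot M_2$ for some positive integers $N_1,N_2$. If the volumes are equal, then $N_1=N_2$.
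\end{lemma}
\begin{proof}
The classes $\{M_1\}$ and $\{M_2\}$ are nonzero in $\sP(X)\otimes\Q$, because their volumes are positive. They are proportional over $\R$, hence over $\Q$. So $N_1\{M_1\}=N_2\{M_2\}$ in $\sP(X)$ for some $N_1,N_2>0$. Apply Lemma~\ref{l:zylev} and compare volumes.
\end{proof}

\subsection{Fundamental classes}

Let $\Gamma$ be a lattice and $M=\Gamma\bs X$. The fundamental class $[M]\in H_d(M,\Z)=H_d(\Gamma,\Z)$ has an image in $H_d(G^\delta,\Z)$, which we also denote by $[M]$. Put
$$z(\Gamma)=v(\Gamma)^{-1}[M]\in H_d(G^\delta,\R).$$
This class does not change under conjugation by $G$. The following construction is well known in constant curvature (cf.~\cite{Du}).

\begin{prop}\label{p:theta}
There is a homomorphism $\Theta:H_d(G^\delta,\Z)\to\sP(X)$ which sends $[\Gamma\bs X]$ to $\{\Gamma\bs X\}$ for every lattice $\Gamma$. In particular, $\Theta\otimes\R$ sends $z(\Gamma)$ to $p(\Gamma)$.
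\end{prop}
\begin{proof}
Let $C_j$ be the free abelian group on $X^{j+1}$. Then $C_*$ is a resolution of $\Z$ by $G$-modules, so there is a canonical map $H_*(G^\delta,\Z)\to H_*((C_*)_G)$. Iterated geodesic coning attaches a singular simplex of $X$ to each tuple. This gives a $G$-equivariant chain map from $C_*$ to the singular complex of $X$.

The image of such a straight $j$-simplex is the image of $[0,1]^j$ under an analytic map. It is therefore a compact subanalytic set of dimension at most $j$. Let $\Delta$ be a straight $d$-simplex. For $x$ outside the image of its boundary, let
$$\deg(\Delta,x)\in H_d(X,X\smallsetminus\{x\})=\Z$$
be the class of $\Delta$. This function of $x$ is locally constant and vanishes outside the image of $\Delta$. The complement of a compact subanalytic set has finitely many components, all subanalytic. So $\deg(\Delta,\cdot)\in\sF(X)$. In $\hyp^n$ it is, up to sign, the indicator function of a geodesic simplex.

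We obtain a $G$-equivariant homomorphism $C_d\to\sF(X)$ which vanishes on boundaries. It induces $\Theta$.

To compute $\Theta([M])$, lift a fundamental cycle of $M$ to a chain in $X$, straighten the chain, and take its degree function $f$. The straightened chain projects again to a fundamental cycle of $M$. Its local degree at the image of $x$ is $\sum_\gamma f(\gamma x)$, so this sum is $1$ almost everywhere. We conclude by \eqref{e:dom}.
\end{proof}

\subsection{Regulators determine the fundamental class}

Every field automorphism $\sigma$ of $\C$ acts on $\bG(\C)$.

\begin{defn}
A \emph{basic representation} is a homomorphism
$$\rho=\tau\circ\sigma:\bG(\C)\longrightarrow\mathrm{SL}_m(\C),$$
where $\sigma$ is an automorphism of $\C$ and $\tau$ is a nontrivial algebraic representation of a simple factor of $\bG_\C$. We let $\sR$ be the subalgebra of $H^*(G^\delta,\C)$ generated by the invariant forms on $X$ and by the classes $\rho^*b_{2j-1}$ with $\rho$ basic.
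\end{defn}

\begin{theo}\label{t:crit}
Let $z$ be a real linear combination of classes $z(\Gamma)$ of algebraic lattices. If $\langle\alpha,z\rangle=0$ for every $\alpha\in\sR$ of degree $d$, then $z=0$.
\end{theo}
\begin{proof}
We may assume that the finitely many lattices involved lie in $\bG(\overline\Q)$. The map $\tG(\R)\to G$ is surjective with finite kernel, and the preimages of algebraic points are algebraic. Lattices are finitely generated. So there is a number field $K\subset\R$ such that all our lattices lie in the image $G_K$ of $\tG(K)$ in $G$. Then $z$ comes from a class $z_K\in H_d(G_K,\R)=H_d(\tG(K),\R)$.

Choose $a\in K$ which is positive at the given embedding $K\subset\R$ and negative at all other real embeddings. Let $L=K(\sqrt a)\subset\R$. Every real embedding of $L$ restricts to the given one on $K$.

By Theorem~\ref{t:BY}, the algebra $H^*(\tG(L),\C)$ is generated by continuous classes at the archimedean places $w$ of $L$. Consider the restrictions of these classes to $\tG(K)$. If $w$ is real, then $\tG(K)\to\tG(L_w)$ is the given inclusion in $\tG(\R)$, and we get invariant forms on $X$. If $w$ is complex, it is given by an embedding which extends to an automorphism $\sigma$ of $\C$. By Proposition~\ref{p:gen}, we then get polynomials in the classes $(\tau\circ\sigma)^*b_{2j-1}$.

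Thus every cohomology class of $\tG(L)$ agrees on $\tG(K)$ with an element of $\sR$. By hypothesis it vanishes on $z_K$. Therefore $z_K$ maps to zero in $H_d(G_L,\R)$, and $z=0$.
\end{proof}

\section{Spectral properties of fundamental classes}

We now evaluate the algebra $\sR$ on lattices. By Theorem~\ref{t:lat}, there are three cases to consider: arithmetic lattices, complex hyperbolic lattices and real hyperbolic lattices. The theorems of the introduction are proved in Section~\ref{s:app}.

\subsection{Arithmetic lattices}

Let $\Gamma$ be an arithmetic lattice defined by $\pi:\bH_\R\to\bG_\R$, and let $\rho=\tau\circ\sigma$ be basic. Let $\pi^\sigma:\bH_\C\to\bG_\C$ be the conjugate of $\pi$ by $\sigma$. For $h\in\bH(\Q)$ we have
$$\rho(\pi(h))=(\tau\circ\pi^\sigma)(h).$$
The algebraic representation $\tau\circ\pi^\sigma$ factors through one simple factor of $\bH_\C$. Since $\bH$ is adjoint, $\bH_\R$ is the product of $\ker\pi$ and a group mapped isomorphically onto $\bG_\R$. So there are two possibilities.
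\begin{itemize}
\item[1.] The factor lies in $(\ker\pi)_\C$. Then $\rho(\Gamma)$ is relatively compact, and we let $\theta_\Gamma(\rho)$ be the trivial representation of $\bG_\C$.
\item[2.] We have $\tau\circ\pi^\sigma=\theta\circ\pi$ for a nontrivial algebraic representation $\theta$ of $\bG_\C$. Then $\rho=\theta$ on a subgroup of finite index in $\Gamma$, and we put $\theta_\Gamma(\rho)=\theta$. Here $\rho(\Gamma)$ is unbounded, because $\Gamma$ is cocompact and $G$ has no compact factor.
\end{itemize}
Complex cohomology injects into the cohomology of a subgroup of finite index. Hence, in both cases, $\rho^*b_{2j-1}$ agrees on $\Gamma$ with the invariant form $\theta_\Gamma(\rho)^*b_{2j-1}$.

As in \cite{Le}, an \emph{orientation} between two $\Q$-groups $\bH_1$, $\bH_2$ is a rational point of $\underline{\mathrm{Isomext}}(\bH_1,\bH_2)$. It is represented by an isomorphism $\varphi:\bH_{1,\C}\to\bH_{2,\C}$ such that $\varphi^{-1}\circ\varphi^\sigma$ is inner for all $\sigma$.

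\begin{prop}\label{p:arith}
For $i=1,2$, let $\Gamma_i$ be an arithmetic lattice defined by $\pi_i:\bH_{i,\R}\to\bG_\R$. Then $z(\Gamma_1)=z(\Gamma_2)$ in each of the following cases.
\begin{itemize}
\item[(a)] Every element of either lattice has a positive power which is conjugate in $\bG(\C)$ to an element of the other.
\item[(b)] There is an orientation between $\bH_1$ and $\bH_2$ which is represented by an isomorphism $\varphi$ with $\pi_2\circ\varphi=\pi_1$.
\item[(c)] The group $G$ has a compact Cartan subgroup.
\end{itemize}
\end{prop}
\begin{proof}
Consider a monomial $\alpha\cup\rho_1^*b_{k_1}\cup\dots\cup\rho_r^*b_{k_r}$ of degree $d$, where $\alpha$ is an invariant form and the $\rho_l$ are basic. On $\Gamma_i$ it is the class of the invariant form
$$\alpha\wedge\theta_{\Gamma_i}(\rho_1)^*b_{k_1}\wedge\dots\wedge\theta_{\Gamma_i}(\rho_r)^*b_{k_r}.$$
Its value on $z(\Gamma_i)$ is the ratio of this form to the volume form. By Theorem~\ref{t:crit}, it suffices to show that the form does not depend on $i$.

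In case (c), the geodesic symmetries of $X$ belong to $G$. So all invariant forms of odd degree vanish, and we are done. In the other cases we fix a basic $\rho=\tau\circ\sigma$, put $\theta_i=\theta_{\Gamma_i}(\rho)$, and show that $\theta_1\simeq\theta_2$.

In case (b), we have
$$\tau\circ\pi_1^\sigma=\tau\circ\pi_2^\sigma\circ\varphi^\sigma\simeq\tau\circ\pi_2^\sigma\circ\varphi .$$
Since $\pi_2\circ\varphi=\pi_1$, the representation $\tau\circ\pi_1^\sigma$ factors through $\pi_1$ if and only if $\tau\circ\pi_2^\sigma$ factors through $\pi_2$. In either event $\theta_1\simeq\theta_2$.

Consider case (a). Both lattices are Zariski dense in $\bG$, so $\rho$ is completely reducible on each of them. A completely reducible complex linear group is relatively compact if and only if all eigenvalues of its elements have modulus one. By (a), this holds for $\rho(\Gamma_1)$ if and only if it holds for $\rho(\Gamma_2)$. If it holds, both $\theta_i$ are trivial.

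Otherwise, $\rho=\theta_i$ on a subgroup $\Gamma_i'$ of finite index in $\Gamma_i$. We may take $\Gamma_1'$ neat. Let $\gamma\in\Gamma_1'$. Some positive power $\gamma^e$ is conjugate in $\bG(\C)$ to an element $\gamma'$ of $\Gamma_2'$. Then $\theta_1(\gamma)^e=\rho(\gamma^e)$ is conjugate to $\rho(\gamma')=\theta_2(\gamma')$, and hence to $\theta_2(\gamma)^e$. By neatness, the eigenvalues of $\theta_1(\gamma)$ and $\theta_2(\gamma)$ together generate a torsion-free group. Therefore $\theta_1(\gamma)$ and $\theta_2(\gamma)$ have the same eigenvalues. As $\Gamma_1'$ is Zariski dense, $\theta_1$ and $\theta_2$ have the same character.
\end{proof}

\subsection{Complex hyperbolic lattices}

\begin{prop}\label{p:cx}
Let $X$ be a complex hyperbolic space of complex dimension at least $2$. Then $z(\Gamma)$ is the same for all lattices $\Gamma$.
\end{prop}
\begin{proof}
Every lattice is algebraic, and $\Gamma\bs X$ is a compact K\"ahler manifold. By Theorem~\ref{t:Rez}, all classes $\rho^*b_{2j-1}$ with $\rho$ basic vanish on $\Gamma$. The value of an invariant form on $z(\Gamma)$ does not depend on $\Gamma$. Now apply Theorem~\ref{t:crit}.
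\end{proof}

\subsection{Real hyperbolic lattices}

In this subsection $X=\hyp^n$ with $n\geq3$. The Galois conjugates of a non-arithmetic lattice need not be bounded, discrete or related to a continuous representation of $G$. We reach their regulators through the trace formula.

\begin{prop}\label{p:key}
Let $n$ be odd. Let $\Gamma_1,\dots,\Gamma_r$ be lattices and let $c_1,\dots,c_r$ be real numbers with $\sum_ic_i\nu_{\Gamma_i}=0$. Then
$$\sum_ic_i\,\langle\rho^*b_n,z(\Gamma_i)\rangle=0$$
for every homomorphism of abstract groups $\rho:G\to\GL_m(\C)$.
\end{prop}
\begin{proof}
Let $B$ be the odd signature operator of $\hyp^n$. It commutes with $G$. For $t>0$, let $k_t(x,y)$ be the kernel of $Be^{-tB^2}$. Fix a point $o\in\hyp^n$, and put
$$f_t(g)=\tr\big(k_t(o,go)\circ g\big),$$
where $g$ acts on the bundle of even forms. This function depends neither on a lattice nor on $\rho$.

Let $\Gamma$ be a lattice. Let $B_\rho$ be the operator on $\Gamma\bs\hyp^n$ attached to $\rho|_\Gamma$, and let $\mu_\Gamma(\lambda)$ be its multiplicities, as in Section~\ref{s:eta}. The norm of $\rho(\gamma)$ grows at most exponentially in the word length of $\gamma$, and so in the distance from $o$ to $\gamma o$. The heat kernel of $B^2$ and its derivatives have Gaussian decay. Since $B_\rho$ lifts to $B\otimes1$, the kernel of $B_\rho e^{-tB_\rho^2}$ is the absolutely convergent series
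$$\sum_{\gamma\in\Gamma}\big(k_t(x,\gamma y)\circ\gamma\big)\otimes\rho(\gamma).$$
Integrating over the diagonal and applying Lidskii's theorem, we get the trace formula with a non-unitary twist (\cite{Mu}; \cite{Sp}, \S5):
$$\frac1{v(\Gamma)}\sum_\lambda\mu_\Gamma(\lambda)\,\lambda e^{-t\lambda^2}
=\frac1{\vol(\Gamma\bs G)}\int_{\Gamma\bs G}\sum_{\gamma\in\Gamma}\tr\rho(\gamma)\,f_t(g^{-1}\gamma g)\,dg .$$
Now we use the fact that $\rho$ is defined on all of $G$. It gives $\tr\rho(\gamma)=\tr\rho(g^{-1}\gamma g)$, so the right-hand side is
$$\int_G\tr\rho\cdot f_t\ d\nu_\Gamma .$$
No continuity of $\rho$ is needed here: $\nu_\Gamma$ is carried by countably many conjugacy classes, and $\tr\rho$ is constant on each of them.

Put $\mu(\lambda)=\sum_ic_i\,v(\Gamma_i)^{-1}\mu_{\Gamma_i}(\lambda)$. The hypothesis now gives
$$\sum_\lambda\mu(\lambda)\,\lambda e^{-t\lambda^2}=0\qquad\text{for all }t>0 .$$
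This series converges absolutely, and each left half-plane contains only finitely many of the exponents $\lambda^2$. If some coefficient were nonzero, then letting $t\to\infty$ would give a nonzero finite sum of purely oscillating exponentials which tends to zero. This is impossible. The coefficient of $e^{-t\lambda^2}$ is $\lambda(\mu(\lambda)-\mu(-\lambda))$. Hence $\mu(\lambda)=\mu(-\lambda)$ for all $\lambda$.

It follows that the eta functions $\eta_i$ of our operators satisfy
$$\sum_ic_i\,v(\Gamma_i)^{-1}\eta_i(u)=0,$$
first for $\mathrm{Re}\,u$ large, and then at $u=0$. The $c_i$ are real. We take imaginary parts and apply Theorem~\ref{t:eta}.
\end{proof}

The eta invariant gives no information on products of Borel classes of lower degree. These products, however, do not affect scissors congruence, because they vanish on the class
$$z^-(\Gamma)=z(\Gamma)+z(\Gamma^s).$$

\begin{prop}\label{p:real}
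Let $\Gamma_1,\Gamma_2$ be lattices. Suppose that $n$ is even, or that
$$\nu_{\Gamma_1}+\nu_{\Gamma_1^s}=\nu_{\Gamma_2}+\nu_{\Gamma_2^s}.$$
Then $z^-(\Gamma_1)=z^-(\Gamma_2)$ and $p(\Gamma_1)=p(\Gamma_2)$. The last equality also holds with polytopes as pieces.
\end{prop}
\begin{proof}
Let $s$ act on $G$ by conjugation. It induces an orientation-reversing isometry from $\Gamma\bs X$ to $\Gamma^s\bs X$, so $s_*z(\Gamma)=-z(\Gamma^s)$. Hence $z=z^-(\Gamma_1)-z^-(\Gamma_2)$ satisfies $s_*z=-z$. Every $s$-invariant cohomology class therefore vanishes on $z$.

Let $\rho=\tau\circ\sigma$ be basic, and let $2j-1<n$. The invariant polynomials of $\mathfrak{so}_{n+1}(\C)$ are generated by polynomials invariant under the full orthogonal group and, if $n$ is odd, by the Pfaffian. The Pfaffian has degree $(n+1)/2>j$. So $\tr(d\tau(Y)^j)$ is invariant under $s$, and so is $\tau^*b_{2j-1}$, by Proposition~\ref{p:gen}. As $s$ is defined over $\Q$, it commutes with $\sigma$. Thus $\rho^*b_{2j-1}$ is $s$-invariant.

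The only invariant forms of positive degree on $\hyp^n$ are the multiples of the volume form. So the part of degree $n$ of $\sR$ is spanned by $s$-invariant classes, by the volume form and, if $n$ is odd, by the classes $\rho^*b_n$. The volume form takes the value $2$ on each $z^-(\Gamma_i)$. The classes $\rho^*b_n$ vanish on $z$ by Proposition~\ref{p:key}. All four lattices are algebraic, so $z=0$ by Theorem~\ref{t:crit}.

Finally, $\Theta$ sends $z^-(\Gamma)$ to $p(\Gamma)+p(\Gamma^s)=2p(\Gamma)$.
\end{proof}

For the hyperbolic plane we need only the classical theory.

\begin{lemma}\label{l:surf}
If $X=\hyp^2$, then $p(\Gamma)$ is the same for all lattices $\Gamma$.
\end{lemma}
\begin{proof}
The areas of two closed hyperbolic surfaces have a rational ratio. Hyperbolic polygons of equal area are scissors congruent, by the Bolyai--Gerwien theorem (cf.~\cite{Du}).
\end{proof}

\subsection{Applications to isospectral spaces}\label{s:app}

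We return to an arbitrary symmetric space $X$ of noncompact type, and we write $M_i=\Gamma_i\bs X$.

\begin{theo}\label{t:main}
Let $\Gamma_1,\Gamma_2$ be representation equivalent lattices in $G$. Then $N\cdot M_1\sim N\cdot M_2$ for some $N\geq1$. If moreover $\Gamma_1$ is irreducible and $X$ is not real hyperbolic, then $[M_1]=[M_2]$ in $H_d(G^\delta,\Q)$.
\end{theo}
\begin{proof}
By Lemma~\ref{l:nu}, the volumes are equal, the blocks are the same, and $\nu_{\Gamma_{1,J}}=\nu_{\Gamma_{2,J}}$ for each block $J$. We claim that $p(\Gamma_{1,J})=p(\Gamma_{2,J})$.

Suppose that $X_J$ is real hyperbolic. Conjugation by $s$ carries $\nu_\Gamma$ to $\nu_{\Gamma^s}$, so the claim follows from Proposition~\ref{p:real} or Lemma~\ref{l:surf}.

If $X_J$ is complex hyperbolic of complex dimension at least $2$, then $z(\Gamma_{1,J})=z(\Gamma_{2,J})$ by Proposition~\ref{p:cx}. In all remaining cases, both lattices are arithmetic by Theorem~\ref{t:lat}. They meet the same conjugacy classes of $G_J$, since they define the same measure. So $z(\Gamma_{1,J})=z(\Gamma_{2,J})$ by Proposition~\ref{p:arith}~(a). In both cases Proposition~\ref{p:theta} gives the claim. When there is only one block, this also proves the second assertion.

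By \eqref{e:prod}, we have $p(\Gamma_1)=p(\Gamma_2)$. The first assertion follows from Lemma~\ref{l:mult}.
\end{proof}

\begin{theo}\label{t:hyp}
Let $M_1,M_2$ be strongly isospectral closed real hyperbolic manifolds of dimension $n$, not necessarily orientable. Then $N\cdot M_1\sim N\cdot M_2$ for some $N\geq1$, with polytopes as pieces. If $n\leq3$, one can take $N=1$.
\end{theo}
\begin{proof}
For $n=2$, the areas are equal and we use the Bolyai--Gerwien theorem. Let $n\geq3$. By Pesce's theorem (\cite{Pe}), the lattices $\Gamma_1,\Gamma_2$ of two strongly isospectral closed hyperbolic manifolds are representation equivalent in $\widehat G$. So they have the same covolume, and $\nu_{\Gamma_1}=\nu_{\Gamma_2}$ on $\widehat G$.

Let $\Lambda_i=\Gamma_i\cap G$. Computing the average which defines $\nu_{\Gamma_i}$ on the two components of $\Lambda_i\bs\widehat G$, we find that the restriction of $\nu_{\Gamma_i}$ to $G$ is $\frac12(\nu_{\Lambda_i}+\nu_{\Lambda_i^s})$. By Proposition~\ref{p:real},
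$$p(\Gamma_1)=p(\Lambda_1)=p(\Lambda_2)=p(\Gamma_2),$$
and we conclude by Lemma~\ref{l:mult}. For $n=3$, the scissors congruence group of hyperbolic polytopes is uniquely divisible, by the work of Dupont, Sah and Suslin (\cite{Du}, Chap.~8). Hence $N$ can be cancelled.
\end{proof}

\begin{theo}\label{t:euler}
Let $\Gamma_1,\Gamma_2$ be lattices in $\widehat G$, and suppose that $M_1$ has nonzero Euler characteristic. Then $p(\Gamma_1)=p(\Gamma_2)$. In particular, if $M_1$ and $M_2$ have the same volume, for instance if they are isospectral on functions, then $N\cdot M_1\sim N\cdot M_2$ for some $N\geq1$.
\end{theo}
\begin{proof}
We may replace $\Gamma_i$ by $\Gamma_i\cap G$. By Hirzebruch's proportionality principle, the compact dual of $X$ has nonzero Euler characteristic. So $G$ has a compact Cartan subgroup, and no factor of $X$ is a real hyperbolic space of odd dimension.

Let $J$ be a block of $\Gamma_i$ such that $\Gamma_{i,J}$ is not arithmetic. Then $X_J$ is complex hyperbolic, or real hyperbolic of even dimension. By Propositions~\ref{p:cx} and \ref{p:real} and Lemma~\ref{l:surf}, all lattices in $G_J$ have the same class $p$. So in \eqref{e:prod} we can replace $\Gamma_{i,J}$ by an arithmetic lattice. This gives arithmetic lattices $\Gamma_i'$ in $G$ with $p(\Gamma_i')=p(\Gamma_i)$. By Proposition~\ref{p:arith}~(c), we have $z(\Gamma_1')=z(\Gamma_2')$. Proposition~\ref{p:theta} and Lemma~\ref{l:mult} finish the proof.
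\end{proof}

The blocks of the two lattices need not agree in Theorem~\ref{t:euler}. It applies, for instance, to a product of two hyperbolic surfaces and an irreducible compact quotient of $\hyp^2\times\hyp^2$. We end with the case in which commensurability is known to fail.

\begin{example}
Let $G=\mathrm{PGL}_n(\R)^\circ$ with $n\geq3$. Let $D_1,D_2$ be central division algebras of degree $n$ over $\Q$ which are split over $\R$. Put $\bH_i=\mathrm{PGL}_1(D_i)$, and let $\pi_i$ be given by a splitting $D_i\otimes\R\simeq\mathrm{M}_n(\R)$. The isomorphism $\pi_2^{-1}\circ\pi_1$ comes from an isomorphism of algebras, so it represents an orientation by the Skolem--Noether theorem. By Proposition~\ref{p:arith}~(b), the corresponding arithmetic manifolds satisfy $N_1\cdot M_1\sim N_2\cdot M_2$ for suitable $N_1,N_2\geq1$. On the other hand, by Mostow rigidity they are commensurable only if $\bH_1\simeq\bH_2$, that is, only if $D_2$ is isomorphic to $D_1$ or to its opposite. The isospectral non-commensurable manifolds of \cite{LSV} are also built from division algebras which are neither isomorphic nor opposite.
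\end{example}

\end{document}
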